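# Size-Ramsey numbers beyond bounded treewidth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Berger, Kohayakawa, Maesaka, Martins, Mendonça, Mota and Parczyk proved that graphs of bounded degree and bounded treewidth have linear size-Ramsey number. We strengthen this to a bound for all values of the treewidth. For any fixed number of colours and any fixed $\Delta\ge2$ and $\varepsilon>0$, every $n$-vertex graph of maximum degree $\Delta$ and treewidth $w$ has size-Ramsey number $O(nw^{1-2/\Delta+\varepsilon})$. In particular, its size-Ramsey number is at most $n^{2-2/\Delta+o(1)}$. This improves the best known exponent for every $\Delta\ge3$, and the new exponent is optimal for partition universal graphs. For bounded-degree planar graphs, for grids, and for fixed powers of these graphs, we prove the bound $O(nw^\varepsilon)$, and hence $n^{1+o(1)}$.

## 1. Introduction

The size-Ramsey number $\hat r_s(H)$ is the least number of edges in a graph $G$ such that every $s$-colouring of $E(G)$ contains a monochromatic copy of $H$. A graph is *$s$-partition universal* for a family $\mathcal F$ if every $s$-colouring of its edges has a colour class that contains every member of $\mathcal F$.

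### Previous results

Berger et al. [6] proved that $\hat r_s(H)=O(n)$ when $H$ is a fixed power of an $n$-vertex tree of bounded degree. Equivalently, this holds whenever $H$ has bounded degree and bounded treewidth. Kamčev, Liebenau, Wood and Yepremyan [19] independently proved the case $s=2$, and Hunter and Sudakov [18] proved an induced version. For $n$-vertex graphs of fixed maximum degree $\Delta$ and unbounded treewidth, the best known results are as follows.

* **Treewidth $w$.** Draganić, Kaufmann, Munhá Correia, Petrova and Steiner [14] proved the bound $O(nw\log n)$, from which the logarithm can be removed using [13]. They also proved the bound $\tilde O(nw^{1-1/\Delta})$ for $w\ge e^{\sqrt{\log n}}$. This gives $\tilde O(n^{3/2-1/(2\Delta)})$ for planar graphs and other proper minor-closed classes.
* **Grids.** Conlon, Nenadov and Trujić [12] proved the bound $O(n^{5/4})$ for the $\sqrt n\times\sqrt n$ grid.
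* **All graphs of maximum degree $\Delta\ge3$.** After the work in [20, 11, 15, 1], the record is due to Campos, Dahia, Marciano and Mota [9]:
$$\hat r_s(H)=O\Big(n^{2-\frac{2(\Delta-1)}{\Delta^2+\Delta-4}}\log^3n\Big).$$
For $\Delta=3$ the exponent is $3/2$, first obtained for two colours by Draganić and Petrova [15]. For $d$-degenerate graphs of bounded degree, Allen and Böttcher [1] proved the bound $n^{2-1/d+o(1)}$.

The best lower bound for a single bounded-degree graph is $n\exp(c\sqrt{\log n})$, due to Tikhomirov [23]. A graph that contains all $n$-vertex graphs of maximum degree $\Delta$ must have $\Omega(n^{2-2/\Delta})$ edges [3].

### New results

**Theorem 1.** For all $\Delta\ge2$, $s\ge1$ and $\varepsilon>0$ there is $C$ such that, for all $n,w\ge1$, every $n$-vertex graph $H$ with maximum degree at most $\Delta$ and treewidth at most $w$ satisfies
$$\hat r_s(H)\le C\,n\,w^{1-2/\Delta+\varepsilon}.$$

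**Theorem 2.** Let $\mathcal M$ be a proper minor-closed class, or the class of finite subgraphs of a grid $\mathbb Z^j$. For all $\Delta,k,s\ge1$ and $\varepsilon>0$ there is $C$ such that, for all $n,w\ge1$, every $n-$vertex $H\in\mathcal M$ with maximum degree at most $\Delta$ and treewidth at most $w$ satisfies
$$\hat r_s(H^k)\le C\,n\,w^{\varepsilon}.$$

Each theorem contains the main theorem of [6]: take $w$ bounded in Theorem 1, or take $H$ to be a tree in Theorem 2. Up to $o(1)$ terms, the exponents of $n$ improve as follows.

| Graphs | Previous exponent | New exponent |
|---|---|---|
| maximum degree $3$ | $3/2$ | $4/3$ |
| maximum degree $\Delta\geq 3$ | $2-\frac{2(\Delta-1)}{\Delta^2+\Delta-4}$ | $2-\frac2\Delta$ |
| planar, maximum degree $\Delta$ | $\frac32-\frac1{2\Delta}$ | $1$ |
| square grid | $5/4$ | $1$ |

Both theorems follow from one statement. Let $\mathcal C$ be a class of graphs of maximum degree at most $\Delta$ that satisfies one of the following conditions.

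* **(D) Bounded density.** There is a real $d\ge1$ such that $e(H[X])\le d|X|$ for all $H\in\mathcal C$ and $X\subseteq V(H)$. In this case put $\alpha=1/d$.
* **(H) Hereditary hyperfiniteness.** For every $\gamma>0$ there is $M$ such that, for all $H\in\mathcal C$ and $X\subseteq V(H)$, one can delete at most $\gamma|X|$ edges of $H[X]$ so that every component has at most $M$ vertices. In this case put $\alpha=1$.

Let $\mathcal C(n,w)$ consist of the members of $\mathcal C$ with at most $n$ vertices and treewidth at most $w$.

**Theorem 3.** For every such class $\mathcal C$, every $s\geq1$ and every $\varepsilon>0$ there is $C$ with the following property. For all $1\le w\le n$, there is an $s$-partition universal graph for $\mathcal C(n,w)$ with at most $Cnw^\varepsilon$ vertices and maximum degree at most $Cw^{1-\alpha+\varepsilon}$.

Case (D) extends the bound of Allen and Böttcher from degeneracy $d$ to density $d$. Proposition 10 shows that the exponent $1-2/\Delta$ is optimal for partition universal graphs, throughout the range of $w$. We do not claim that it is optimal for individual size-Ramsey numbers.

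### Outline and sources of ideas

Section 3 finds boundedly many partitions of $V(H)$ into bounded parts such that every edge lies inside a part in almost exactly an $\alpha$ fraction of them. Section 4 uses these partitions to encode the vertices by vectors of bounded length $L$. Along every edge, exactly $T\approx(1-\alpha)L$ coordinates change, and the changes alternate in sign. All edges then have the same type for the purposes of Ramsey's theorem.

The host is a product of two graphs. The first has bounded degree and accommodates a tree-partition of $H$ (Section 5). The second is a Cayley graph on $\mathbb F_q^L$ of degree $O(q^T)$. In Section 6, Ramsey's theorem gives a monochromatic homomorphic image of $H$, and we make the homomorphism injective by local changes that preserve colours.

Alon and Capalbo [2] used product hosts, in which edges are constrained in a $2/\Delta$ fraction of the coordinates, for uncoloured universality; see also [4]. Building on a bounded-degree Ramsey host follows [12, 14]. Section 5 is an ordered and robust variant of the theorem of [6], based on a dichotomy like theirs. The final step is related to the dependent random choice embedding of Conlon, Fox and Sudakov [10].

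## 2. Conventions and tools

Fix $\mathcal C$, $\Delta$ and $\alpha$ as above. A *bounded* quantity, or *constant*, may depend on these and on the other fixed parameters, but never on $H$, $n$ or $w$. We write $[m]=\{1,\dots,m\}$. Besides Ramsey's theorem and Brouwer's fixed point theorem, we use the following results.

**(T1) Product Ramsey theorem.** For all $h,m,\sigma$ there is $m'$ such that every $\sigma$-colouring of $[m']^h\times[m']^h$ admits $m$-element sets $A_1,\dots,A_h\subseteq[m']$ with the following property. For $a,b\in A_1\times\dots\times A_h$, the colour of $(a,b)$ depends only on the sign vector $\operatorname{sgn}(b-a)\in\{+,-,0\}^h$.

Indeed, Ramsey's theorem gives $hm$ integers on which the colour depends only on the order type of the $2h$ entries. Split these integers into $h$ consecutive sets of size $m$.

**(T2) Friedman–Pippenger [16].** Suppose a nonempty graph satisfies $|N(X)|\ge(d_0+1)|X|$ for all vertex sets $X$ with $|X|\le 2N-2$. Then it contains every tree with at most $N$ vertices and maximum degree at most $d_0$. Here $N(X)$ is the set of vertices that have a neighbour in $X$.

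**(T3) Expanders** (see [8]). There is a function $\rho$ such that, for every even $n_0\ge4$, some cubic graph on $n_0$ vertices has the following property. For every $\gamma>0$, any two sets of at least $\gamma n_0$ vertices are at distance at most $\rho(\gamma)$.

**(T4) Distel–Wood [13, Theorem 2].** Let $H$ have treewidth at most $w$ and maximum degree at most $\Delta$. Then there are a tree $S$ and a map $t:V(H)\to V(S)$ such that adjacent vertices have equal or adjacent images, every fibre has size at most $18(w+1)\Delta$, and
$$\Delta(S)\le6\Delta,\qquad |V(S)|\le\max\{1,|V(H)|/(2w+2)\}.$$

## 3. Partitions that treat all edges equally

An edge is *inner* in a vertex partition if its ends lie in the same part. An *$M$-partition* is a partition into parts of size at most $M$.

**Proposition 4.** For every $\delta>0$ there are $k,M$ such that every $H\in\mathcal C$ has $M$-partitions $P_1,\dots,P_k$ for which each edge is inner in at least $(\alpha-\delta)k$ and at most $(\alpha+\delta)k$ of them.

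Both inequalities will be needed, so the dual problem involves edge weights of both signs. We solve that problem by a local algorithm. Locality is what makes $k$ bounded.

**Lemma 5.** For every $\gamma>0$ there are $M,R$ such that the following holds for each $H\in\mathcal C$. To every $X\subseteq V(H)$ and $\omega:E(H[X])\to[-1,1]$ one can assign an $M$-partition of $X$ so that:

1. the inner edges have total weight at least $\alpha\,\omega(E(H[X]))-\gamma|X|$;
2. the part containing a vertex $v$ is determined by the restrictions of $X$ and $\omega$ to the ball of radius $R$ about $v$ in $H$.

*Proof.* Once $M$ is chosen, colour the connected vertex sets of $H$ of size at most $M$ with boundedly many colours, so that sets of the same colour are at distance more than $2M$. This colouring does not depend on $X$ or $\omega$. A *sweep* runs through the colours in order, treating all sets of one colour simultaneously. Our algorithms use boundedly many sweeps, and each decision uses only information within bounded distance. This gives property 2.

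*Case (H).* We greedily remove sets with small boundary, as in [17]. Take $M$ from (H) with $\gamma/8$ in place of $\gamma$, and start with $Y=X$. When a connected set $Z$ is treated, check whether $Z\subseteq Y$ and $e(Z,Y\setminus Z)\le\gamma|Z|/2$. If so, make $Z$ a part and remove it from $Y$.

At the start of a sweep, $Y$ has an $M$-partition into connected sets with at most $\gamma|Y|/8$ edges between them. Those sets that pass the check at this time cover at least half of $Y$. Each of them loses a vertex during the sweep, since it still passes the check if it is intact when treated. So each sweep removes at least $|Y|/(2M)$ vertices.

After boundedly many sweeps, $|Y|\le\gamma|X|/(2\Delta)$. Make the remaining vertices singletons. At most $\gamma|X|$ edges of $H[X]$ are not inner, which gives property 1.

*Case (D).* We use a truncated form of average-linkage clustering. Fix an integer $b\ge\max\{2,\Delta/\gamma\}$, and put
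$$M=2b(1+\Delta b)^b,\qquad \theta_i=1-i/b\quad(0\le i\le b).$$
Start with the partition of $X$ into singleton *clusters*. A cluster is *small* if it has fewer than $b$ vertices, and *large* otherwise. The *average* of two adjacent clusters is the mean weight of the edges between them. For $i=1,\dots,b$, round $i$ has two phases.

* Phase 1: as long as possible, merge two adjacent small clusters whose average exceeds $\theta_i$.
* Phase 2: as long as possible, merge a small cluster with an adjacent large cluster if their average exceeds $\theta_i$.

Throughout Phase 2, adjacent small clusters have average at most $\theta_i$. Hence a large cluster can absorb only small clusters that were adjacent to it at the start of that phase. Its size therefore grows by a factor of at most $1+\Delta b$ per round. A new large cluster has fewer than $2b$ vertices, so all clusters have size at most $M$. They are also connected.

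We implement each phase by $2M$ sweeps. When an edge of $H[X]$ is treated, we merge the clusters at its ends if the phase permits it. Simultaneous merges involve disjoint clusters, so we may regard them as consecutive.

To see that $2M$ sweeps suffice, suppose that clusters $Z,Z'$ could still be merged afterwards. At the start of each of these sweeps, some adjacent clusters $Z_1\subseteq Z$ and $Z_1'\subseteq Z'$ had average greater than $\theta_i$. In Phase 1 both were small. In Phase 2 exactly one was small. So this pair was eligible, and the sweep performed a merge inside $Z$ or inside $Z'$. But there are fewer than $|Z|+|Z'|\le2M$ such merges, a contradiction.

It remains to prove property 1. Call a pair of adjacent clusters *open* if at least one of them is small. Call an edge *closed* if it does not join an open pair. Closed edges stay closed. After round $i$, every open pair has average at most $\theta_i$. After a merge, the average of any open pair is a convex combination of averages of previously open pairs. Thus all open pairs have average at most $\theta_{i-1}$ throughout round $i$.

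Let $m_i$ and $g_i$ be the numbers of closed and inner edges after round $i$, so that $m_0=g_0=0$. The edges closed by one merge are all the edges of certain previously open pairs. The edges that never close have total weight at most $0$. Therefore
$$\omega(E(H[X]))\le\sum_{i=1}^b\theta_{i-1}(m_i-m_{i-1})=\frac1b\sum_{i=1}^bm_i. \tag{1}$$
On the other hand, the final weight of the inner edges is at least
$$\sum_{i=1}^b\theta_i(g_i-g_{i-1})=\frac1b\sum_{i=1}^{b-1}g_i. \tag{2}$$

After round $i$, let $U$ be the union of the large clusters, and let $a$ be the number of edges inside small clusters. By (D), we have $m_i=e(H[U])+a\le d(|U|+a)$. Since large clusters are connected,
$$g_i\ge(1-1/b)|U|+a\ge(1-1/b)\alpha m_i.$$
With $e=e(H[X])$, this gives $g_i\ge\alpha m_i-e/b$. By (1) and (2), the inner edges have weight at least $\alpha\,\omega(E(H[X]))-2e/b$. Finally, $2e/b\le\Delta|X|/b\le\gamma|X|$. ∎

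Next we allow unbounded weights by splitting the vertices into bands of comparable weight. A similar device appears in [22].

**Lemma 6.** For every $\delta>0$ there are $a,M,D$ such that the following holds for each $H=(V,E)\in\mathcal C$. To every $\omega\in\mathbb R^E$ one can assign a list of $a$ $M$-partitions of $V$ so that the proportion $F_e(\omega)$ of them in which $e$ is inner satisfies
$$\sum_{e\in E}\omega_e\big(\alpha-F_e(\omega)\big)\le\delta\|\omega\|_1. \tag{3}$$
Moreover, each function $F_e$ depends on at most $D$ coordinates of $\omega$.

*Proof.* Take an integer $a\ge\max\{2,(2\Delta+3)/\delta\}$, and apply Lemma 5 with $\gamma=a^{-a-1}$. Put $W(v)=\sum_{e\ni v}|\omega_e|$, so that $\sum_vW(v)=2\|\omega\|_1$. Vertices with $W(v)=0$ will always be singletons. For the other vertices put $\ell(v)=\lfloor\log_aW(v)\rfloor$.

For $i\in[a]$ and $j\in\mathbb Z$, define the *band* $X_{ij}$ and its scale by
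$$X_{ij}=\{v: aj+i\le\ell(v)<a(j+1)+i\},\qquad \Lambda_{ij}=a^{a(j+1)+i}.$$
On this band, $a^{-a}\Lambda_{ij}\le W(v)<\Lambda_{ij}$. Form the $i$th partition by applying Lemma 5 to each $X_{ij}$ with weights $\omega/\Lambda_{ij}$. Then $F_{uv}$ depends only on the weights of edges that meet the ball of radius $R$ about $u$.

For each $i$, the error terms from Lemma 5 sum to
$$\sum_j\gamma\Lambda_{ij}|X_{ij}|\le\frac1a\sum_vW(v)=\frac2a\|\omega\|_1.$$
An edge $e=uv$ between different bands causes a further error of at most $|\omega_e|$. If $|\ell(u)-\ell(v)|\le1$, this happens for at most one $i$. Averaged over $i$, these edges contribute at most $\|\omega\|_1/a$. If $\ell(u)\ge\ell(v)+2$, then $|\omega_e|\le W(v)\le W(u)/a$, so all such edges contribute at most $2\Delta\|\omega\|_1/a$. Adding the three errors proves (3). ∎

*Proof of Proposition 4.* We may assume that $\delta<1$ and $E\ne\emptyset$, and it suffices to obtain error $3\delta$. Apply Lemma 6. For $x\in\mathbb R^E$ and $\xi\in[0,1)$, put $x^\xi=(\lfloor x_e+\xi\rfloor)_{e\in E}$, and define
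$$\phi_e(x)=\int_0^1F_e(x^\xi)\,d\xi.$$
This function is continuous, since $x^\xi\ne y^\xi$ only on a set of measure at most $\|x-y\|_1$. As $\|x^\xi-x\|_\infty\le1$, inequality (3) gives
$$\sum_ex_e\big(\alpha-\phi_e(x)\big)\le\delta\|x\|_1+2|E|. \tag{4}$$

Let $h(u)=\operatorname{sgn}(u)\max\{|u|-\delta,0\}$ and $A=2|E|/\delta^2$. Brouwer's theorem on $[-A,A]^E$ gives a point $x$ with $x_e=A\,h(\alpha-\phi_e(x))$ for all $e$. At this point,
$$x_e\big(\alpha-\phi_e(x)\big)=\delta|x_e|+x_e^2/A.$$
By (4), we get $\sum_ex_e^2\le2A|E|=\delta^2A^2$. Hence $|\alpha-\phi_e(x)|\le\delta+|x_e|/A\le2\delta$ for every $e$.

For fixed $e$, the function $\xi\mapsto F_e(x^\xi)$ is a $[0,1]$-valued step function with at most $D$ jumps. Put $t=\lceil D/\delta\rceil$. The mean of this function over $\xi\in\{0,1/t,\dots,(t-1)/t\}$ is within $D/t\le\delta$ of $\phi_e(x)$. So the $k=at$ partitions assigned to these $t$ vectors $x^\xi$ are as required. ∎

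## 4. Giving all edges the same type

A function $g:V(H)\to\mathbb Z$ *cuts* an edge $uv$ if $g(u)\ne g(v)$. Its *cells* are the vertex sets of the components that remain when the cut edges are deleted.

**Proposition 7.** For all $r$ and $\varepsilon>0$ there are integers $L,T,M,m\ge2$ with
$$T\le L,\qquad L-1\ge1/\varepsilon,\qquad T\le(1-\alpha+\varepsilon)(L-1)$$
such that the following holds. For every $H\in\mathcal C$ and every proper colouring $c_0:V(H)\to[r]$, there are functions $g_1,\dots,g_L:V(H)\to[m]$ such that:

1. for every edge $uv$ with $c_0(u)<c_0(v)$, the sequence $(g_i(v)-g_i(u))_{i\in[L]}$ has exactly $T$ nonzero terms, and their signs are $+,-,+,-,\dots$;
2. all cells of all the $g_i$ have size at most $M$, and the cells of $g_L$ are singletons.

*Proof.* A *move* from an orientation of $H$ is a function $g:V(H)\to\mathbb Z$ with $g(u)\le g(v)$ for every arc $u\to v$. Performing the move reverses the edges that it cuts. If $g$ is a move, then $g,-g$ is a sequence of two moves that restores the orientation. We call it the *loop of $g$*.

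Let $O_0$ orient every edge towards its end with the larger value of $c_0$. In any sequence of moves starting at $O_0$, the signs along each edge alternate as required. We construct such a sequence that cuts all edges equally often.

Apply Proposition 4 with $\delta=\varepsilon/(4\Delta)$ to get $P_1,\dots,P_k$ and $M\ge2$. Split $E(H)$ into $2\Delta$ matchings. Regard them as partitions $P_{k+1},\dots,P_{k+2\Delta}$ of $V(H)$ into edges and singletons.

For each $j\in[k+2\Delta]$, greedily choose $f_j:V(H)\to[\Delta M+1]$ that is constant on each part of $P_j$ and differs on adjacent parts. Let $c_j=Mf_j+\nu_j$, where $\nu_j:V(H)\to\{0,\dots,M-1\}$ is injective on each part. Then $c_j$ is a proper colouring. Let $O_j$ orient every edge towards the larger value of $c_j$.

*Step 1: a tour of the orientations.* Take the common refinement of $c_0,\dots,c_{k+2\Delta}$ and a proper $(\Delta^2+1)$-colouring of $H^2$. It has boundedly many classes, and the edges between any two classes form a matching. Every $O_j$ is induced by some linear order of the classes.

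Two consecutive classes in such an order can be swapped in two moves. Let $g$ give each vertex the rank of its class, and obtain $g'$ from $g$ by giving both classes the smaller of their two ranks. The move $g$ reverses every edge. The move $-g'$ then reverses every edge except those between the two classes. The cells of both moves have size at most $2$.

So there is a sequence of moves of bounded even length that starts at $O_0$, visits $O_1,\dots,O_{k+2\Delta}$, and returns to $O_0$. By appending one or more loops of $c_0$, we make its length a constant $2L_0$. Its last move has singleton cells.

*Step 2: repetition.* Let $B$ be a large constant. For each $j\le k$, insert $B$ loops of $f_j$ at the visit to $O_j$. The sequence still returns to $O_0$, so each edge $e$ is cut an even number $2t_e$ of times. By Proposition 4,
$$(1-\alpha-\delta)kB\le t_e\le(1-\alpha+\delta)kB+L_0.$$
Put $t=\lceil(1-\alpha+\delta)kB\rceil+L_0$ and $J=\lceil2\delta kB\rceil+L_0+1$. Then $0\le t-t_e\le J$ for every $e$.

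*Step 3: equalisation.* For each $j>k$, insert $J$ loops at the visit to $O_j$. The function defining the $i$th loop equals $Mf_j$ on both ends of each matching edge $e$ of $P_j$ with $t-t_e<i$, and equals $c_j$ elsewhere. This is a move from $O_j$, and it cuts all edges except those matching edges.

Each edge $e$ is cut in exactly $(2\Delta-1)J+t-t_e$ of the new loops. So the final sequence has length $L$ and cuts every edge exactly $T$ times, where
$$L=2L_0+2kB+4\Delta J,\qquad T=2t+2(2\Delta-1)J\le L.$$
We have $L-1\ge2kB$, and as $B\to\infty$,
$$\frac{T}{2kB}\to1-\alpha+(4\Delta-1)\delta<1-\alpha+\varepsilon.$$
Hence a sufficiently large $B$ gives the stated inequalities. All moves take bounded values, so adding a constant puts their values in some $[m]$. ∎

## 5. An ordered Ramsey lemma for trees

We first record a standard consequence of (T2).

**Lemma 8.** Let $\kappa=4d_0+5$ and $u\ge N\geq1$. Suppose a bipartite graph has classes of size at least $\kappa u$, and has an edge between any two $u$-element subsets of different classes. Then it contains every tree with at most $N$ vertices and maximum degree at most $d_0$.

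*Proof.* Take a maximal vertex set $Z$ with $|Z|\le4u$ and $|N(Z)|\le(d_0+1)|Z|$. If $Z$ had $u$ vertices in one class, then $|N(Z)|>(\kappa-1)u\ge(d_0+1)|Z|$, which is false. So $|Z|<2u$, and deleting $Z\cup N(Z)$ leaves a nonempty graph.

Let $X$ be a nonempty set of at most $2N$ remaining vertices. Its neighbourhood in the remaining graph is $N(X)\setminus N(Z)$. By the maximality of $Z$, this set has more than $(d_0+1)|X|$ vertices. Now apply (T2). ∎

An *arc* of an undirected graph is an ordered pair of adjacent vertices. Given a colouring of the arcs, a *$c$-chain* is a sequence $y_1,\dots,y_p$ such that $(y_i,y_j)$ is an arc of colour $c$ whenever $i<j$.

**Proposition 9.** For all $r,d_0,\sigma$ there is $C$ such that, for every $N\ge2$, some graph $G_0$ with at most $CN$ vertices and maximum degree at most $C$ has the following property.

Let $Y$ contain at least half of the vertices of $G_0$, and let the arcs of $G_0$ be $\sigma$-coloured. Let $S$ be a tree with $2\le|V(S)|\le N$ and $\Delta(S)\le d_0$. Then there are a colour $c$, a proper colouring $\pi:V(S)\to\{0,1\}$ and an injection $\psi:V(S)\times[r]\to Y$ such that
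$$\psi(t,1),\dots,\psi(t,r),\psi(t',1),\dots,\psi(t',r)$$
is a $c$-chain for every edge $tt'$ of $S$ with $\pi(t)=0$.

*Proof.* Let $h=\sigma+1$, and let $\ell$ be the number given by (T1) for $h,2r,\sigma$. Let $\kappa=4d_0+5$. Starting from $\gamma_0=1/2$ and $\rho_0=0$, define
$$Z_j=\sigma\ell^{2rj+2},\qquad\gamma_{j+1}=\frac{\gamma_j}{4\ell(2\kappa)^{Z_j}},\qquad\rho_{j+1}=2\rho_j+2\rho(\gamma_{j+1}).$$
Let $\Gamma$ be the graph from (T3) on $n_0=2\lceil\kappa/\gamma_h\rceil N$ vertices, and let $G_0$ be its $\rho_h$th power. Suppose the conclusion fails for some $Y$, some colouring and some $S$.

For disjoint vertex sets $U,U'$, a *link from $U$ to $U'$* is a $c$-chain of $2r$ vertices, for any colour $c$, whose first $r$ vertices lie in $U$ and whose last $r$ vertices lie in $U'$. A *$0$-block* is a single vertex of $Y$. A *$(j+1)$-block* is a union of $\ell$ disjoint $j$-blocks with no link from any one of them to another.

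We claim that for each $j\le h$ there are at least $\gamma_jn_0$ disjoint $j$-blocks, each of diameter at most $\rho_j$ in the metric of $\Gamma$. This holds for $j=0$.

Suppose it holds for some $j<h$. Form $\ell$ disjoint families of these $j$-blocks, all of the same size, which is at least $\gamma_jn_0/(2\ell)$. Number the $\ell^j$ vertices of each block. The *type* of a link between two blocks consists of its colour and the numbers of its $2r$ vertices. There are at most $\sigma\ell^{2rj}$ types.

Consider an ordered pair of families and a type. Join a block of the first family to a block of the second if there is a link of this type from the former to the latter. A copy of $S$ in this bipartite graph would give the conclusion of the proposition, so there is none. By Lemma 8, we can therefore remove all these links by shrinking both families by a factor of at most $2\kappa$. Shrink the other families to the same size.

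Do this for all ordered pairs and all types, which takes at most $Z_j$ steps. The families always have size at least $2\gamma_{j+1}n_0\ge\kappa N$, so Lemma 8 applies at every step. In the end there are no links between blocks of different families.

Now form $(j+1)$-blocks greedily. While fewer than $\gamma_{j+1}n_0$ have been formed, each family has at least $\gamma_{j+1}n_0$ unused blocks. By (T3), fewer than $\gamma_{j+1}n_0\le n_0/\ell$ vertices are at distance more than $\rho(\gamma_{j+1})$ from the union of these blocks. Hence some vertex is within distance $\rho(\gamma_{j+1})$ of an unused block from each family. The union of these $\ell$ blocks is a new $(j+1)$-block of diameter at most $\rho_{j+1}$. This proves the claim.

In particular, some $h$-block is a clique of $G_0$. Index it by $[\ell]^h$ so that fixing the first $i$ coordinates gives one of its constituent $(h-i)$-blocks. Apply (T1), colouring the diagonal pairs arbitrarily, and identify each resulting set with $[2r]$ in increasing order.

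For $i\in[h]$, let $c_i$ be the colour of the sign vector with $i-1$ zeros followed by plus signs. Since $h>\sigma$, we have $c_i=c_j$ for some $i<j$. For $x\in[r]$ put
$$u_x=(\underbrace{1,\dots,1}_{j-1},x,\dots,x),\qquad u'_x=(\underbrace{1,\dots,1}_{i-1},\underbrace{2,\dots,2}_{j-i},r+x,\dots,r+x).$$
Then $u_1,\dots,u_r,u_1',\dots,u_r'$ is a $c_i$-chain. It links two constituent $(h-i)$-blocks of the same $(h-i+1)$-block, a contradiction. ∎

## 6. Proof of Theorem 3

Conditions (D) and (H) are preserved when $\mathcal C$ is closed under disjoint unions, so assume that it is. It then suffices to construct a host in which every colouring contains each $H\in\mathcal C(n,w)$ in some colour. Indeed, use the host for $\mathcal C(sn,w)$. If each colour $i$ missed some $H_i\in\mathcal C(n,w)$, then the disjoint union of the $H_i$ would have no monochromatic copy.

### 6.1 The host

Choose the following, in order.

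* Take $L,T,M,m$ from Proposition 7 with $r=2(\Delta+1)$, and put $D=2L\Delta M$.
* Take $K$ such that every $s$-colouring of the $T$-subsets of $[K]$ has a monochromatic $L$-set.
* Take $m'$ from (T1) for $K,m,s+1$. Put $I=[K]\times[m']$. Let $\Sigma$ be the set of all functions $[m']^K\times[m']^K\to\{0,\dots,s\}$, which we call *tables*.
* Take $G_0$ from Proposition 9 with $r=\Delta+1$, $d_0=6\Delta$, $\sigma=|\Sigma|$ and $N=\lceil2n/w\rceil$.
* Take a prime $q$ with $C_1w^{1/(L-1)}\le q\le2C_1w^{1/(L-1)}$, where $C_1\ge K$ is a large constant specified in §6.5.

For $j\in[K]$ let $\mathbf d_j=(1,j,\dots,j^{L-1})\in\mathbb F_q^L$. Any $L$ of these vectors form a basis.

The host $G$ has vertex set $V(G_0)\times\mathbb F_q^L$. Two vertices $(y,p)$ and $(y',p')$ are adjacent if $yy'\in E(G_0)$ and $p-p'$ lies in the span of some $T$ of the vectors $\mathbf d_j$. Thus
$$|V(G)|=O\big((n/w)q^L\big)=O(nw^\varepsilon),\qquad\Delta(G)=O(q^T)=O(w^{1-\alpha+\varepsilon}).$$

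Fix a colouring of $E(G)$ with colours $1,\dots,s$, and fix $H\in\mathcal C(n,w)$. For $z\in\mathbb F_q^I$ and $a\in[m']^K$, put
$$p_a(z)=\sum_{j=1}^Kz_{j,a_j}\mathbf d_j.$$
For each arc $(y,y')$ of $G_0$, define a table $f_{yy'}(z)\in\Sigma$ as follows. Its entry at $(a,b)$ is the colour of the edge joining $(y,p_a(z))$ and $(y',p_b(z))$, or $0$ if there is no such edge. The entry is nonzero whenever $a$ and $b$ differ in at most $T$ coordinates.

### 6.2 Choosing a flexible vector $z$

A *substitution* is a partial map $\theta$ from $I$ to $[D]$. For $x\in\mathbb F_q^D$, obtain $z^{\theta,x}$ from $z$ by replacing $z_\iota$ with $x_{\theta(\iota)}$ for every $\iota$ in the domain of $\theta$.

A *test at $y\in V(G_0)$* consists of an index $\iota\in I$ and a list of at most $D$ pairs $(\vec e,\theta)$. In each pair, $\theta$ is a substitution and $\vec e$ is an arc whose ends are within distance $M$ of $y$ in $G_0$. The *outcome* of the test at $(z,x)$ is the list of the tables $f_{\vec e}(z^{\theta,x})$. Let $\mu(z,x)>0$ be the proportion of $\lambda\in\mathbb F_q$ for which replacing $z_\iota$ by $\lambda$ leaves the outcome unchanged.

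Fix $x$ and all coordinates of $z$ except $z_\iota$. The mean of $1/\mu$ over $z_\iota$ equals the number of outcomes that occur, so it is at most $|\Sigma|^D$.

The number of tests at any vertex is at most a constant $Z$ that does not depend on $q$. Put $B_0=2Z|\Sigma|^D$. Call $y$ *good for $z$* if every test at $y$ satisfies
$$\mathbb E_x\big[1/\mu(z,x)\big]\le B_0, \tag{5}$$
where $x$ is uniform in $\mathbb F_q^D$. By Markov's inequality and a union bound, each $y$ is good for at least half of all $z$. We may therefore fix $z$ for which the set $Y$ of good vertices contains at least half of $V(G_0)$.

### 6.3 A monochromatic homomorphism

Take $S$ and $t:V(H)\to V(S)$ from (T4). If $S$ is a single vertex, add a leaf, so that $2\le|V(S)|\le N$. Colour each arc $(y,y')$ of $G_0$ by the table $f_{yy'}(z)$. Proposition 9 gives a table $f^*$ and maps $\pi,\psi$.

Choose a proper colouring $\chi:V(H)\to[\Delta+1]$, and define
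$$y(v)=\psi(t(v),\chi(v))\in Y,\qquad c_0(v)=(\Delta+1)\pi(t(v))+\chi(v).$$
Then $c_0$ is a proper colouring with $2(\Delta+1)$ colours. Write $u\to v$ if $uv\in E(H)$ and $c_0(u)<c_0(v)$. For every $u\to v$, the pair $(y(u),y(v))$ is an arc of $G_0$ and
$$f_{y(u)y(v)}(z)=f^*. \tag{6}$$
Every fibre of $y$ has size at most $w_0=36\Delta w$.

Apply (T1) to $f^*$ to get $m$-sets $A_1,\dots,A_K$. For each $T$-subset of $[K]$, consider the sign vector supported on it whose nonzero entries are $+,-,+,-,\dots$. Its value under $f^*$ lies in $[s]$. By the choice of $K$, there are $j_1<\dots<j_L$ such that all $T$-subsets of $\{j_1,\dots,j_L\}$ give the same colour, say red.

Take $g_1,\dots,g_L$ from Proposition 7 for $H$ and $c_0$. Define $a(v)\in A_1\times\dots\times A_K$ as follows. Its coordinate $j_i$ is the $g_i(v)$th smallest element of $A_{j_i}$, and every other coordinate $j$ is $\min A_j$. Property 1 of Proposition 7 gives
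$$f^*(a(u),a(v))=\text{red}\qquad\text{for every }u\to v. \tag{7}$$
So $v\mapsto(y(v),p_{a(v)}(z))$ is a homomorphism from $H$ to the red graph. We now modify it to make it injective.

### 6.4 Relabelling the cells

From now on, a *cell* is a cell of one of $g_1,\dots,g_L$. Cells belonging to different indices $i$ are regarded as different. The *index* of a cell $\tau$ of $g_i$ is
$$\iota(\tau)=(j_i,a(v)_{j_i})\in I,$$
which is the same for all $v\in\tau$.

Two distinct cells are *neighbours* if some edge of $H$ meets both. Each cell meets at most $\Delta M$ edges and has at most $D$ neighbours. Neighbours have different indices, because $g_i$ takes different values on any two of its cells that are joined by an edge.

For each $i$, split the cells of $g_i$ into $D+1$ *batches*, none containing two neighbours. Order all $L(D+1)$ batches by increasing $i$. We go through the batches in order and give each cell $\tau$ a *label* $x_\tau\in\mathbb F_q$, one cell at a time.

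For an edge $e$ of $H$, obtain $z^e$ from $z$ by replacing $z_{\iota(\tau)}$ with $x_\tau$ for every already labelled cell $\tau$ that meets $e$. This is well defined because these cells have different indices. We maintain
$$f_{y(u)y(v)}(z^{uv})=f^*\qquad\text{for every }u\to v. \tag{8}$$
Initially this is (6).

Define constants
$$B_b=B_{b-1}(2DB_{b-1})^D\quad(1\le b\le L(D+1)),\qquad\eta=\frac1{2B_{L(D+1)}}.$$
They do not depend on $q$ or $C_1$.

**Claim.** At each step we can offer at least $\eta q$ labels that preserve (8), regardless of which offered labels were chosen at earlier steps.

*Proof.* Let $\tau$ be a cell, and let $\tau_1,\dots,\tau_h$ be its neighbours in earlier batches, where $h\le D$. Associate with $\tau$ the following test. Its index is $\iota(\tau)$. For each edge $u\to v$ meeting $\tau$, its list contains the arc $(y(u),y(v))$, paired with the substitution that sends $\iota(\tau_l)$ to $l$ for each $\tau_l$ meeting $uv$. None of these substitutions has $\iota(\tau)$ in its domain.

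Since $\tau$ is connected, $|\tau|\le M$, and $y$ is a homomorphism, this is a test at $y(v_0)\in Y$ for any $v_0\in\tau$. Write $\mu_\tau$ for its function $\mu$.

Until $\tau$ is labelled, let $\Phi_\tau$ be the mean of $1/\mu_\tau(z,x)$ when $x_l=x_{\tau_l}$ for each already labelled $\tau_l$ and the other coordinates of $x$ are independent and uniform. This quantity has three properties.

* Initially $\Phi_\tau\le B_0$, by (5).
* It changes only when an earlier neighbour of $\tau$ is labelled. The mean of its new value, over all $q$ possible labels, is its old value.
* When it is the turn of $\tau$, exactly $q/\Phi_\tau$ labels for $\tau$ preserve (8).

For the third property, note that all coordinates of $x$ used by the test are then fixed. The outcome consists of the tables in (8) for the edges meeting $\tau$. Replacing $z_{\iota(\tau)}$ by $\lambda$ changes these tables exactly as setting $x_\tau=\lambda$ does, and labelling $\tau$ affects no other edge.

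We ensure by induction that $\Phi_\tau\le B_b$ for every unlabelled $\tau$ after batch $b$. Let $\tau$ lie in batch $b$. It has no neighbour in that batch, so at its turn at least $q/B_{b-1}$ labels preserve (8).

Discard every label that would multiply $\Phi_{\tau'}$ by more than $2DB_{b-1}$ for some later neighbour $\tau'$. By Markov's inequality, this discards at most $D\cdot q/(2DB_{b-1})$ labels. We offer the remaining labels, of which there are at least $q/(2B_{b-1})\ge\eta q$. Each $\Phi_{\tau'}$ changes at most $D$ times during the batch, so it is at most $B_b$ afterwards. ∎

### 6.5 Injectivity

Put $\beta=\eta q/(2M)$. Choose $C_1$ so large that $\beta\ge2$ and $\beta^{L-1}\ge w_0=36\Delta w$.

Let $x_i(v)$ denote the label of the cell of $g_i$ containing $v$. An *$i$-group* is a maximal set of vertices of $H$ with the same value of $(y(v),x_1(v),\dots,x_i(v))$. Every $0$-group has size at most $w_0$. For $1\le i<L$, we choose among the offered labels so that every $i$-group has size at most
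$$w_i=w_{i-1}/\beta+M.$$

While labelling the cells of $g_i$, call a label *full* for an $(i-1)$-group if at least $w_{i-1}/\beta$ vertices of the group have already received it as their $i$th label. Each group has at most $\beta$ full labels. A cell meets at most $M$ groups, and $M\beta<\eta q$. So we can choose an offered label that is not full for any of these groups. This gives the required bound.

It follows that $w_{L-1}\le w_0\beta^{-(L-1)}+2M\le2M+1$. The cells of $g_L$ are singletons, and $\eta q\ge4M$. We can therefore choose their labels to be distinct within each $(L-1)$-group. Thus $v\mapsto(y(v),x_1(v),\dots,x_L(v))$ is injective.

Finally, put
$$p(v)=\sum_{i=1}^Lx_i(v)\,\mathbf d_{j_i}+\sum_{j\notin\{j_1,\dots,j_L\}}z_{j,\min A_j}\,\mathbf d_j.$$
The vectors $\mathbf d_{j_i}$ form a basis, so $v\mapsto(y(v),p(v))$ is injective. For every $u\to v$ we have $p(u)=p_{a(u)}(z^{uv})$ and $p(v)=p_{a(v)}(z^{uv})$. By (7) and (8), the images of $u$ and $v$ are joined by a red edge. We have found a red copy of $H$, and Theorem 3 follows. ∎

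## 7. Consequences and sharpness

*Proof of Theorem 1.* Graphs of maximum degree at most $\Delta$ satisfy (D) with $d=\Delta/2$. We may assume that $w\le n$. Apply Theorem 3 with $\varepsilon/2$ in place of $\varepsilon$. ∎

*Proof of Theorem 2.* The graphs of maximum degree at most $\Delta$ in a proper minor-closed class satisfy (H). This is the standard consequence of applying the separator theorem of Alon, Seymour and Thomas [5] recursively, as in Lipton and Tarjan [21]. Subgraphs of $\mathbb Z^j$ also satisfy (H), since a randomly shifted partition into cubes of side $b$ separates the ends of each edge with probability $1/b$.

Condition (H) passes to $k$th powers. Given $X\subseteq V(H)$, let $X'$ be the set of vertices within distance $k$ of $X$, so that $|X'|\le(\Delta+1)^k|X|$. Delete at most $\gamma|X'|$ edges of $H[X']$ to leave components of bounded size. An edge of $H^k[X]$ between different components comes from a path of length at most $k$ through a deleted edge. There are $O_{\Delta,k}(\gamma|X|)$ such paths.

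Replacing each bag of a tree-decomposition of $H$ by the set of vertices within distance $k$ of it shows that $H^k$ has treewidth at most $(\Delta+1)^k(w+1)$. Now apply Theorem 3 with $\alpha=1$ and with $\varepsilon/2$ in place of $\varepsilon$. ∎

The following extends the counting bound of [3] to all treewidths. Together with Theorem 3, it determines the minimum number of edges of a partition universal graph for this family up to a factor $O_{\Delta,s,\varepsilon}(w^\varepsilon)$.

**Proposition 10.** For every $\Delta\ge3$ there is $c>0$ such that the following holds for $2\le w\le n$. If $G$ contains every graph with at most $n$ vertices, maximum degree at most $\Delta$ and treewidth at most $w$, then $e(G)\ge cnw^{1-2/\Delta}$.

*Proof.* Since $G$ contains an $n$-vertex path, we may assume that $w$ is large. We may also assume that $w$ is even and that $G$ has no isolated vertices. Let $\mathcal F$ be the set of isomorphism types of connected $\Delta$-regular graphs on $w$ vertices. By the asymptotic enumeration of regular graphs, and because almost all of them are connected (see [7]),
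$$|\mathcal F|\ge c_1^w\,w^{(\Delta/2-1)w}$$
for some $c_1=c_1(\Delta)>0$.

Put $D=8e(G)/n$. Each $F\in\mathcal F$ has at least $n/(2w)$ disjoint copies in $G$. At least half of these are *light*, meaning that the $G$-degrees of their vertices sum to at most $wD$.

Generate a random subgraph of $G$ as follows. Start at a uniformly random vertex, and process up to $w$ vertices in order of discovery. To process a vertex, choose $j\in\{0,\dots,\Delta\}$ uniformly, and then add $j$ independent uniformly random edges at that vertex.

Fix a light copy and a breadth-first order of its vertices. Let $j_v\le\Delta$ be the number of its edges from $v$ to later vertices, so that $\sum_vj_v=\Delta w/2$. The process generates this copy with probability at least
$$\frac{(\Delta+1)^{-w}}{2e(G)}\prod_v\deg_G(v)^{-j_v}\ge\frac{(\Delta+1)^{-w}}{2e(G)}(2D)^{-\Delta w/2},$$
by the AM–GM inequality. There are at least $|\mathcal F|n/(4w)$ light copies, so
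$$|\mathcal F|\le wD(\Delta+1)^w(2D)^{\Delta w/2}.$$
If $D\ge w$, we are done. Otherwise $wD\le4^w$, and comparing the two bounds on $|\mathcal F|$ gives $D=\Omega(w^{1-2/\Delta})$. ∎

Our argument does not remove the factor $w^\varepsilon$. In particular, it leaves open whether grids and bounded-degree planar graphs have linear size-Ramsey number.
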